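\documentclass[10pt,a4paper]{amsart}
\usepackage[a4paper,marginratio=1:1]{geometry}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}

\title[Harmonic maps with BMO boundary values]{Harmonic maps to symmetric spaces with boundary values of bounded mean oscillation}
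\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The asymptotic Dirichlet problem for harmonic maps from an arbitrary nonparabolic Riemannian manifold to an arbitrary symmetric space of noncompact type is shown to be well posed in a class of maps of bounded mean oscillation. The data are measurable maps from the Poisson boundary of the domain to the Furstenberg boundary of the target. As an application, the problem with data on the distinguished boundary is solved, with uniqueness, for symmetric domains of every rank and dimension.
\end{abstract}

\maketitle

\section*{Introduction}

The asymptotic Dirichlet problem asks for a harmonic map between noncompact manifolds with prescribed values at infinity. For real hyperbolic spaces and $C^1$ data with nowhere vanishing differential, it was solved by Li and Tam \cite{LT1,LT2}; see also Akutagawa \cite{Ak} and, for other spaces of rank one, Donnelly \cite{Do}. Quasisymmetric data are the subject of the Schoen--Li--Wang conjecture \cite{LW}, which was settled by Markovic \cite{Ma1,Ma2}, Lemm and Markovic \cite{LM}, and Benoist and Hulin \cite{BH1,BH2}. Existence is also known for nonconstant analytic maps of the circle \cite{STW} and quasiregular maps of spheres \cite{PS}.

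Two recent papers go beyond rank one. Akutagawa and Matsumoto \cite{AM} raised the problem for symmetric spaces of higher rank and constructed harmonic maps $\HH^2\times\HH^2\to\HH^{m+1}$ with smooth nondegenerate data on the torus at infinity. Their construction needs both factors to be two-dimensional, and their solutions are not shown to lie in the class where they prove uniqueness. Riestenberg and Smillie \cite{RS} found a stability condition under which a coarsely Lipschitz map, defined on a complete manifold with Ricci curvature bounded below, is at bounded distance from a harmonic map. They deduced that positive quasisymmetric curves of full flags in $\R^d$ have harmonic extensions to $\HH^2$.

For harmonic functions a single statement, the Poisson formula, covers all domains. Our aim is a statement of the same generality for harmonic maps.

Let $X$ be a connected Riemannian manifold that has a Green function. We assume neither completeness nor any curvature bound. Let $W_t$ be its Brownian motion, $\B$ its Poisson boundary, $W_\infty\in\B$ the exit point, and $\nu_x$ the harmonic measure on $\B$ seen from $x$. Let $Y$ be a symmetric space of noncompact type, $\overline Y$ its Furstenberg (maximal Satake) compactification, and $\F_Y\subset\overline Y$ its Furstenberg boundary. We write $(z|\eta)_p\in[0,\infty]$ for the Gromov product at $p\in Y$ of $z\in Y\cup\F_Y$ and $\eta\in\F_Y$; it is recalled in \eqref{eq:gromov}. For measurable $\varphi\colon\B\to\F_Y$ and continuous $u\colon X\to Y$, put
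\begin{align*}
\norm{\varphi}_*&=\sup_{x\in X}\ \inf_{p\in Y}\ \sup_{\eta\in\F_Y}\int_\B(\varphi(\xi)|\eta)_p\,d\nu_x(\xi),\\
\norm{u}_*&=\sup_{x\in U\Subset X}\ \sup_{\eta\in\F_Y}\E_x\,(u(W_{\tau_U})|\eta)_{u(x)},
\end{align*}
where $\tau_U$ is the exit time from the open set $U$. A map is of \emph{bounded mean oscillation} (BMO) if its norm is finite. We say that $u$ has \emph{boundary value} $\varphi$ if $u(W_t)\to\varphi(W_\infty)$ almost surely as $t$ tends to the lifetime.

\begin{thm}\label{thm:main}
Let $X$ and $Y$ be as above.
\begin{enumerate}[(1)]
\item Every BMO map $\varphi\colon\B\to\F_Y$ is the boundary value of exactly one BMO harmonic map $\cP\varphi\colon X\to Y$. Moreover, $\norm{\varphi}_*\le\norm{\cP\varphi}_*\le C(1+\norm{\varphi}_*)$, where $C$ depends only on $Y$.
\item Conversely, if $u$ is a BMO harmonic map and $u(W_t)$ almost surely accumulates only on $\F_Y$, then $u=\cP\varphi$ for a BMO map $\varphi$, unique up to null sets.
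\item If $\varphi_n$ converges in measure to a BMO map $\varphi$ and $\sup_n\norm{\varphi_n}_*<\infty$, then $\cP\varphi_n\to\cP\varphi$ in $C^\infty_{\mathrm{loc}}$.
\end{enumerate}
\end{thm}

For $Y=\HH^{m+1}$, the hypothesis on $\varphi\colon\B\to S^m$ says precisely that $\log\abs{\varphi-a}$ is a BMO function, uniformly in $a\in S^m$ (Remark \ref{rem:classical}).

When $X=G/K_X$ is itself a symmetric space of noncompact type, $\B=\F_X$ by Furstenberg's theorem \cite{Fu,GJT}. Each simple restricted root $\alpha$ of $X$ defines an invariant distribution $\cD_\alpha$ on $\F_X$, modeled on $\mathfrak g_{-\alpha}$. It also defines a fibration of $\F_X$ by spheres, with tangent spaces modeled on $\mathfrak g_{-\alpha}\oplus\mathfrak g_{-2\alpha}$. We call these spheres \emph{slices}. Each is the boundary of a symmetric space of rank one. For a product of hyperbolic spaces, $\overline X$ is the product of the closed balls, $\F_X$ is the distinguished boundary, and a slice is obtained by fixing all variables but one. We write $\cD_\gamma$ for the corresponding distributions on $\F_Y$.

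\begin{thm}\label{thm:symmetric}
Let $X$ and $Y$ be symmetric spaces of noncompact type, and let $\varphi\colon\F_X\to\F_Y$ satisfy one of the following.
\begin{enumerate}[(a)]
\item $\varphi$ is $C^1$, $d\varphi$ maps $\bigoplus_\alpha\cD_\alpha$ into $\bigoplus_\gamma\cD_\gamma$, and each component $\cD_\alpha\to\cD_\gamma$ is nonzero at every point.
\item $Y$ has rank one, $\varphi$ is $C^\infty$, and its restriction to each slice is at no point constant to infinite order.
\item $X$ and $Y$ have rank one, and $\varphi$ is the boundary map of a quasi-isometric embedding.
\end{enumerate}
Then $\varphi$ is BMO, $u=\cP\varphi$ has bounded energy density, and $u(x)\to\varphi(\xi)$ as $x\to\xi\in\F_X$. If $Y$ has rank one, then $u$ extends to a continuous map $\overline X\to\overline Y$ with
\begin{equation}\label{eq:corner}
u|_{\F_X}=\varphi,\qquad u(\overline X\setminus\F_X)\subset Y,
\end{equation}
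and it is the only harmonic map of bounded energy density that has such an extension.
\end{thm}

For $X=\HH^{m_1+1}\times\HH^{m_2+1}$ and $Y=\HH^{m+1}$, condition (a) is the nonvanishing of the factorwise differential assumed in \cite{AM}. Thus the theorem of \cite{AM} holds in all dimensions, for $C^1$ data, and with uniqueness. Condition (b) holds for every real-analytic map that is nonconstant on each slice. Case (c) gives a new proof of the main theorem of \cite{BH1}, and our uniqueness statement does not assume the competing map to be quasi-isometric.

Theorem \ref{thm:main} is not confined to maps that are stable in the sense of \cite{RS}, even for $X=Y=\HH^2$. Indeed, every inner function on a disk or polydisk is a BMO harmonic map (Remark \ref{rem:classical}), and a Blaschke product with zeros of unbounded multiplicity is almost constant on arbitrarily large balls.

Uniqueness requires some restriction on $u$, since every circle homeomorphism has continuum many harmonic extensions \cite{KZ}. In higher rank it also requires more of $\varphi$ than a nonvanishing differential: the parallel copies of $SL_2(\R)/SO(2)$ in $SL_3(\R)/SO(3)$ share one analytic boundary curve. We make no claim about data that are not BMO, or about data in partial flag manifolds.

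Section \ref{sec:prelim} contains the preliminaries and a uniqueness theorem. The central estimate is proved in Section \ref{sec:estimate}. As in \cite{BH1}, we examine a point where a harmonic map is farthest from a comparison map, and as in \cite{RS}, the contradiction comes from the growth of Busemann functions on average. The new points are to localize by a stopping time defined in the target, which removes all dependence on the geometry of $X$, and to measure distance by a polyhedral norm, which forces a large singular value gap at the extremal point. For the probabilistic approach to harmonic maps with bounded image, see \cite{Ke}; for their boundary values at infinity, see \cite{BH3}. We construct the comparison map in Section \ref{sec:approx} and prove the two theorems in Sections \ref{sec:proof} and \ref{sec:symmetric}.

\section{Preliminary observations}\label{sec:prelim}

We normalize $W_t$ to have generator $\Delta$. If $U\Subset X$ is open, $\tau=\tau_U$, and $F$ is $C^2$ near $\overline U$, then $\E_x\tau<\infty$ and
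\begin{equation}\label{eq:dynkin}
\E_xF(W_\tau)-F(x)=\E_x\int_0^\tau\Delta F(W_t)\,dt.
\end{equation}
We use the defining properties of the Poisson boundary. The law of $W_\infty$ is $\nu_x$, and every shift-invariant random variable is almost surely a function of $W_\infty$. For bounded measurable $F$ on $\B$, the function $x\mapsto\int F\,d\nu_x$ is harmonic and tends to $F(W_\infty)$ along almost every path. Given $\varphi\colon\B\to\F_Y$, we always write $\mu_x=\varphi_*\nu_x$. Then
\begin{equation}\label{eq:martingale}
\E_x\,\mu_{W_\tau}=\mu_x,\qquad \mu_{W_t}\to\delta_{\varphi(W_\infty)}\quad\text{weakly, almost surely.}
\end{equation}

Write $Y=H/K$, where $H$ is the identity component of the isometry group and $K$ is the stabilizer of $o\in Y$. Let $\mathfrak h=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition, $\mathfrak a^+\subset\mathfrak a\subset\mathfrak p$ a closed Weyl chamber, $\gamma_1,\dots,\gamma_r$ the simple restricted roots, and $P$ the minimal parabolic subgroup. Thus $\F_Y=H/P$, and $K$ acts transitively on it.

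For each $i$ there is an irreducible representation $V_i$ of $H$ with the following properties (Tits; see \cite[Chapter 6]{BQ}). Its highest restricted weight $\chi_i$ is a positive multiple of the $i$th fundamental weight, and the highest weight space is a line $\R e_i$, whose stabilizer is a maximal parabolic subgroup. The other weights have the form $\chi_i-\gamma_i-\sum_jn_j\gamma_j$ with $n_j\ge0$. We choose an inner product on $V_i$ for which $K$ is orthogonal, $\mathfrak p$ is symmetric, and $\abs{e_i}=1$. If $h=ke^Z$ with $k\in K$ and $Z\in\mathfrak a^+$, then on $V_i$
\begin{equation}\label{eq:gap}
\norm h=e^{\chi_i(Z)},\qquad \bigl\lVert h/\norm h-ke_ie_i^T\bigr\rVert\le e^{-\gamma_i(Z)}.
\end{equation}
The closed cone $\cC_i=\R\cdot Ke_i$ is invariant under $g$ and $g^T$ for all $g\in H$. An element of $K$ representing the reflection in $\gamma_i$ sends $e_i$ to a unit vector $e_i'\in\cC_i$, orthogonal to $e_i$, whose weight differs from $\chi_i$ by a multiple of $\gamma_i$.

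For $p=go$, put $Q_p^i=gg^T\in\operatorname{End}V_i$. The compactification $\overline Y$ is the closure of $Y$ under the embedding $p\mapsto(Q_p^i/\tr Q_p^i)_i$. In particular, $k_ne^{Z_n}o$ with $Z_n\in\mathfrak a^+$ tends to $\zeta\in\F_Y$ if and only if $k_nP\to\zeta$ and $\gamma_i(Z_n)\to\infty$ for all $i$.

For $\zeta=kP$, let $v_\zeta^i=\pm ke_i$. For $\eta\in\F_Y$, let $\ell_\eta^i=v_{\eta^*}^i$, where $*$ is the geodesic symmetry at $o$. Then $v^i_{g\zeta}$ is proportional to $gv^i_\zeta$, and $\ell^i_{g\eta}$ to $g^{-T}\ell^i_\eta$. For $p=go$ and $q=ho$, define
\begin{equation}\label{eq:gromov}
(q|\eta)_p=\sum_{i}\log\frac{\norm{g^{-1}h}_{V_i}\,\abs{g^T\ell^i_\eta}}{\abs{h^T\ell^i_\eta}},\qquad
(\zeta|\eta)_p=\sum_{i}\log\frac{\abs{g^{-1}v^i_\zeta}\,\abs{g^T\ell^i_\eta}}{\abs{\ip{v^i_\zeta,\ell^i_\eta}}}.
\end{equation}
Every summand is nonnegative and $H$-invariant, and it is uniformly Lipschitz in $p$ and $q$ when finite. By \eqref{eq:gap}, $(q|\eta)_p\to(\zeta|\eta)_p$ as $q\to\zeta$. In rank one, $(\zeta|\eta)_p=\infty$ exactly when $\zeta=\eta$.

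All these objects, and the harmonic map equation, split over the irreducible factors of $Y$. \emph{We therefore assume from now on that $Y$ is irreducible.} Unless stated otherwise, $c$ and $C$ are positive constants depending only on $Y$.

Put $D_i(p,q)=\log\norm{g^{-1}h}_{V_i}$ and $b_\eta^i(p)=\log\abs{g^T\ell_\eta^i}$, and let $D$ and $b_\eta$ be their sums over $i$. Put also $\beta_\zeta(p)=\sum_i\log\abs{g^{-1}v_\zeta^i}$. Then
\begin{equation}\label{eq:split}
(q|\eta)_p=D(p,q)+b_\eta(p)-b_\eta(q),\qquad
(\zeta|\eta)_p=\beta_\zeta(p)+b_\eta(p)+(\zeta|\eta)_o.
\end{equation}
Each $b_\eta^i$ is a positive multiple of a Busemann function; it is smooth and convex. Each $D_i$ satisfies the triangle inequality, although it need not be symmetric. Since $Y$ is irreducible, there is $c_1\in(0,1]$ with $c_1d\le D_i\le Cd$. Keeping one summand in the definition of $\norm f_*$, we see that if $f(x)=o$ and $\tau=\tau_U$, then
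\begin{equation}\label{eq:drift}
\E_x\,b^i_\eta(f(W_\tau))\ge c_1\E_x\,d(o,f(W_\tau))-\norm f_*\qquad\text{for all $i$ and $\eta$.}
\end{equation}

Let $m_p$ be the probability measure on $\F_Y$ invariant under the stabilizer of $p$. The logarithm of the modulus of a nonzero analytic function on $K$ is integrable, so there is $c_0<\infty$ with
\begin{equation}\label{eq:average}
\int(\zeta|\eta)_p\,dm_p(\eta)=c_0,\qquad \int(q|\eta)_p\,dm_p(\eta)\le c_0.
\end{equation}
The inequality holds because $(ke^Zo|\eta)_o\le(kP|\eta)_o$ for $Z\in\mathfrak a^+$.

\begin{lem}\label{lem:schubert}
For $v\in V_i$, put $\Sigma(v)=\cC_i\cap v^\perp$. If $v,v'\in\cC_i$ are unit vectors and $\Sigma(v)\subset\Sigma(v')$, then $v'=\pm v$.
\end{lem}

\begin{proof}
Write $v'=\pm kv$ with $k\in K$, so that $\Sigma(v')=k\Sigma(v)$. A compact metric space is not isometric to a proper subset of itself. Applying this to the unit vectors in $\Sigma(v')$ gives $k\Sigma(v)=\Sigma(v)$. Hence the group $\{g\in H: g^{-T}\Sigma(v)=\Sigma(v)\}$ contains $k$, as well as the stabilizer of $\R v$. It is a proper subgroup, because $\{0\}\ne\Sigma(v)\ne\cC_i$. A maximal parabolic subgroup is a maximal subgroup, so $kv=\pm v$.
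\end{proof}

We use the following coarse substitute for the barycenter of Douady and Earle \cite{DE}.

\begin{dfn}
Let $\mu$ be a probability measure on $\F_Y$. We call $\mu$ \emph{nondegenerate} if $\mu\{(\cdot|\eta)_o=\infty\}=0$ for every $\eta$. A point $p$ is a \emph{$(\Lambda,\varepsilon)$-center} of $\mu$ if $\mu\{(\cdot|\eta)_p>\Lambda\}\le\varepsilon$ for every $\eta$. We put
\[
M(\mu,p)=\sup_\eta\int(\zeta|\eta)_p\,d\mu(\zeta).
\]
A map $\varphi$ is \emph{nondegenerate} if the measures $\mu_x$ are.
\end{dfn}

If $M(\mu,p)\le A$, then $\mu$ is nondegenerate and $p$ is a $(10A,1/10)$-center.

\begin{prop}\label{prop:centers}\leavevmode
\begin{enumerate}[(1)]
\item Any two $(\Lambda,1/5)$-centers of $\mu$ are at distance at most $C(1+\Lambda)$.
\item If $\mu_n\to\mu$ weakly and $\mu$ is nondegenerate, then for some $\Lambda$ and all large $n$, the point $o$ is a $(\Lambda,1/10)$-center of $\mu_n$.
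\item If $\mu_n\to\delta_\zeta$ weakly and $p_n$ is a $(\Lambda,1/5)$-center of $\mu_n$, then $p_n\to\zeta$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $p,q$ be the centers. Given $\eta,\eta'$, there is $\zeta$ whose four products with $\eta,\eta'$ at $p,q$ all lie in $[0,\Lambda]$. By \eqref{eq:split}, $\abs{(q|\eta)_p-(q|\eta')_p}\le2\Lambda$. Averaging over $\eta'$ gives $(q|\eta)_p\le2\Lambda+c_0$ for all $\eta$. We may assume that $p=o$ and $q=e^{-Z}o$ with $Z\in\mathfrak a^+$. The choice $\ell^i_\eta=e_i$ gives $b_\eta(q)\le0$, so $D(p,q)\le2\Lambda+c_0$.

(2) Otherwise there are $n_j\to\infty$ and $\eta_j\to\eta$ with $\mu_{n_j}\{(\cdot|\eta_j)_o>j\}>1/10$. The function $e^{-(\cdot|\cdot)_o}$ is uniformly continuous on $\F_Y\times\F_Y$. So for each $\varepsilon>0$, the closed set $\{e^{-(\cdot|\eta)_o}\le\varepsilon\}$ has $\mu$-measure at least $1/10$. This contradicts nondegeneracy.

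(3) Write $p_n=g_no$ with $g_n=k_ne^{Z_n}$ and $Z_n\in\mathfrak a^+$, and fix $i$. Pass to any subsequence along which $k_n\to k$, $g_n/\norm{g_n}\to L$ on $V_i$, and $\gamma_i(Z_n)$ converges in $[0,\infty]$. For each $\eta$ there are $\zeta_n\to\zeta$ with $(\zeta_n|\eta)_{p_n}\le\Lambda$. Therefore
\[
\abs{\ip{v^i_{\zeta_n},\ell^i_\eta}}\ge e^{-\Lambda}\abs{g_n^T\ell^i_\eta}/\norm{g_n}.
\]
In the limit, $L^T$ vanishes on $\Sigma(v^i_\zeta)$. By Lemma \ref{lem:schubert}, every unit vector of $\cC_i$ in the range of $L$ is $\pm v_\zeta^i$. This range contains $ke_i$, and it also contains $ke_i'$ if $\gamma_i(Z_n)$ is bounded. Hence $ke_i=\pm v_\zeta^i$ and $\gamma_i(Z_n)\to\infty$. As $i$ and the subsequence were arbitrary, $p_n\to\zeta$.
\end{proof}

We next prove uniqueness. For stable maps on a cocompact domain, a corresponding result is in \cite{RS}. The trace identity below is familiar from the theory of Hermitian--Einstein metrics \cite[Lemma 3.1]{Si}.

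\begin{thm}\label{thm:uniqueness}
Let $u,v\colon X\to Y$ be harmonic maps at bounded distance from each other. If $u$ is BMO and $u(W_t)$ is almost surely unbounded, then $u=v$.
\end{thm}

\begin{proof}
We work in $V=V_1$, where $\mathfrak h$ acts faithfully. Put $s=Q_u^{-1}Q_v$, $\omega=Q_u^{-1}dQ_u$, and $\omega'=Q_v^{-1}dQ_v$. Along a geodesic, $Q=ge^{2tZ}g^T$ satisfies $\ddot Q=\dot QQ^{-1}\dot Q$. So harmonicity implies that $\omega$ and $\omega'$ are divergence-free. Summing over an orthonormal frame, we obtain
\[
ds=-\omega s+s\omega',\qquad \Delta s=\sum_a(-\omega_a\,\partial_as+\partial_as\,\omega'_a).
\]
The matrices $s$, $\omega_a$, and $s\omega'_a$ are self-adjoint for $\ip{Q_u\cdot,\cdot}$, and $s$ is positive. Thus the adjoint of $\partial_as$ is $(\partial_as)^\dagger=s(\omega'_a-\omega_a)$, and
\begin{equation}\label{eq:trace}
\Delta\tr s=\sum_a\tr\bigl(\partial_as\,s^{-1}(\partial_as)^\dagger\bigr).
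\end{equation}
The function $\tr s$ is bounded and unchanged when both maps are moved by $H$. Since $\det s=1$, we have $\tr s\ge\dim V$, with equality exactly where $u=v$.

Suppose that $\sup\tr s>\dim V$, and take $x_n$ with $\tr s(x_n)\to\sup\tr s$. For each $n$, move both maps so that $u(x_n)=o$, and write $v(x_n)=e^{Z_n}o$ with $Z_n\in\mathfrak p$. We may assume $Z_n\to Z\ne0$. Fix $R>2\norm u_*/c_1$. Let $\tau_n$ be the exit time from the intersection of $\{d(o,u)<R\}$ with a relatively compact domain, so large that $d(o,u(W_{\tau_n}))=R$ with $\Prob_{x_n}$-probability at least $1/2$.

Up to time $\tau_n$, both maps stay in a compact set independent of $n$. Since $\Delta\, d(o,u)^2\ge2\abs{du}^2$, and likewise for $v$, formulas \eqref{eq:dynkin} and \eqref{eq:trace} give
\[
\E_{x_n}\int_0^{\tau_n}(\abs{du}^2+\abs{dv}^2)\,dt=O(1),\qquad \E_{x_n}\int_0^{\tau_n}\abs{ds}^2dt\to0.
\]
Also $\Delta\abs{s-e^{2Z_n}}^2\le2\abs{ds}^2+O(1)\abs{ds}(\abs{du}+\abs{dv})$. By \eqref{eq:dynkin} and the Cauchy--Schwarz inequality, $\E_{x_n}\abs{s(W_{\tau_n})-e^{2Z_n}}^2\to0$.

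Let $\lambda$ be a weak limit point of the laws of $u(W_{\tau_n})$. As $Q_us$ is symmetric, $Q_qe^{2Z}$ is symmetric for $\lambda$-almost every $q$. This means that $q=e^{Z'}o$ with $Z'\in\mathfrak p$ and $[Z,Z']=0$. On the other hand, \eqref{eq:drift} gives
\begin{equation}\label{eq:positive}
\int b^i_\eta\,d\lambda\ge c_1R/2-\norm u_*>0\qquad\text{for all $i$ and $\eta$.}
\end{equation}
Conjugating by $K$, assume $Z\in\mathfrak a^+$. Then $\ip{Z,\cdot}=\sum t_i\chi_i$ on $\mathfrak a$, where $t_i$ is a positive multiple of $\gamma_i(Z)$. If $t_i>0$, then $\R e_i$ is an eigenspace of $Z$, so $Z'$ preserves it. The eigenvalue is $\ip{Z'e_i,e_i}=\chi_i(Z'_{\mathfrak a})$, where $Z'_{\mathfrak a}$ is the orthogonal projection to $\mathfrak a$. With $\ell_\eta^i=e_i$ we get
\[
\sum_it_ib_\eta^i(e^{Z'}o)=\ip{Z,Z'}.
\]
So \eqref{eq:positive} yields $\int\ip{Z,Z'}\,d\lambda>0$. The same argument for $-Z$ yields the opposite inequality, a contradiction.
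\end{proof}

\section{A distance estimate for harmonic maps on compact domains}\label{sec:estimate}

The constant in the next theorem is independent of $X$ and $\Omega$, and even of their dimension.

\begin{thm}\label{thm:estimate}
Let $f\colon X\to Y$ be a continuous BMO map and $\Omega\Subset X$ a domain. If $u\colon\overline\Omega\to Y$ is continuous, harmonic in $\Omega$, and equal to $f$ on $\partial\Omega$, then
\[
d(u,f)\le C(1+\norm f_*)\qquad\text{in }\Omega.
\]
\end{thm}

\begin{proof}
Put $R=2(\norm f_*+2)/c_1$. Fix $Z_0$ in the interior of $\mathfrak a^+$, and let
\[
S=\max_{x\in\overline\Omega}\ \max_j\frac{D_j(u(x),f(x))}{\chi_j(Z_0)}.
\]
It suffices to reach a contradiction when $S/R$ exceeds a large constant depending only on $Y$. Let the maximum be attained at $x_0\in\Omega$ with $j=i$, and put $s=S\chi_i(Z_0)$. We may assume $f(x_0)=o$.

Let $w=u^*$ be the composition of $u$ with the symmetry at $o$, which is again harmonic. If $w=ho$ and $f=go$, then $Q_u^j=h^{-T}h^{-1}$, so
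\begin{equation}\label{eq:reflect}
D_j(u,f)=\log\norm{g^Th}_{V_j},\qquad D_j(u,o)=D_j(o,w).
\end{equation}
For a small $\varepsilon>0$, to be fixed in Step 1, define
\[
U=\{x\in\Omega: d(o,f(x))<R,\ \ D_i(o,w(x))>(1-\varepsilon)s\}.
\]
This open set contains $x_0$. At a point of $\overline U\cap\partial\Omega$ we would have $(1-\varepsilon)s\le CR$, so $\overline U\subset\Omega$. Start the Brownian motion at $x_0$, and write $\tau=\tau_U$, $w_\tau=w(W_\tau)$, and $f_\tau=f(W_\tau)$.

\emph{Step 1: the $i$th root is large on $\overline U$.}
At a point of $\overline U$, write $w=ke^Zo$ with $Z\in\mathfrak a^+$. The triangle inequality and the definition of $U$ give
\begin{equation}\label{eq:upper}
\chi_j(Z)\le S\chi_j(Z_0)+CR\quad\text{for all }j,\qquad \chi_i(Z)\ge(1-\varepsilon)S\chi_i(Z_0).
\end{equation}
Distinct simple roots have nonpositive inner product, so $\gamma_i=a\chi_i-\sum_{j\ne i}a_j\chi_j$ with $a>0$ and $a_j\ge0$. Hence
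\[
\gamma_i(Z)\ge S\gamma_i(Z_0)-\varepsilon aS\chi_i(Z_0)-CR.
\]
We fix $\varepsilon\in(0,1/2)$, depending only on $Y$, so that for large $S/R$
\begin{equation}\label{eq:largegap}
\gamma_i(Z)\ge cS,\qquad d(o,w)\le CS\qquad\text{on }\overline U.
\end{equation}

\emph{Step 2: at time $\tau$, the map $f$ has probably moved by $R$.}
Write $w(x_0)=k_0e^{Z}o$ as above, and choose $\eta$ with $\ell:=\ell_\eta^i=k_0e_i$. The function $b_\eta^i\circ w$ is subharmonic, equals $s$ at $x_0$, and is at most $D_i(o,w)$. Therefore
\begin{equation}\label{eq:submean}
\E\,D_i(o,w_\tau)\ge s.
\end{equation}
By \eqref{eq:upper}, $D_i(o,w_\tau)\le s+CR$. On the event $d(o,f_\tau)<R$ we have $D_i(o,w_\tau)=(1-\varepsilon)s$. This event thus has probability at most $CR/(\varepsilon s)\le1/2$. Now \eqref{eq:drift} and the choice of $R$ give
\begin{equation}\label{eq:gain}
\E\,b_\eta^i(f_\tau)\ge2.
\end{equation}

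\emph{Step 3: the direction of $w$ hardly changes.}
For $q=ho$, define
\[
\theta(q)=1-\frac{\abs{h^T\ell}^2}{\tr(hh^T)},
\]
with $h$ acting on $V_i$. We claim that for $h=ke^Z$ with $Z\in\mathfrak a^+$,
\begin{equation}\label{eq:hessian}
\abs{\nabla^2\theta}(q)\le Ce^{-\gamma_i(Z)},\qquad \min_\pm\abs{ke_i\pm\ell}^2\le C\theta(q).
\end{equation}
For a unit vector $Z'\in\mathfrak p$, the value of $\theta$ along the geodesic $he^{tZ'}o$ is
\[
\Theta(L,t)=1-\frac{\ip{Le^{2tZ'}L^T\ell,\ell}}{\tr(Le^{2tZ'}L^T)},\qquad L=h/\norm h.
\]
The function $\Theta$ is smooth for $L\ne0$, and it is independent of $t$ when $L$ has rank one. The segment from $h/\norm h$ to $ke_ie_i^T$ consists of matrices of norm one, and by \eqref{eq:gap} its length is at most $e^{-\gamma_i(Z)}$. Applying the mean value theorem to $\partial_t^2\Theta(\cdot,0)$ proves the first inequality. For the second, use $hh^T\ge\norm h^2(ke_i)(ke_i)^T$ to get
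\[
\theta(q)=\frac{\tr((I-\ell\ell^T)hh^T)}{\tr(hh^T)}\ge\frac{1-\ip{ke_i,\ell}^2}{\dim V_i}.
\]

By \eqref{eq:largegap} and the choice of $\ell$, we have $\theta(w(x_0))\le Ce^{-cS}$. Since $w$ is harmonic, \eqref{eq:hessian} gives $\Delta(\theta\circ w)\le Ce^{-cS}\abs{dw}^2$ on $U$. Moreover,
\[
2\,\E\int_0^\tau\abs{dw}^2dt\le\E\,d(o,w_\tau)^2\le CS^2.
\]
It follows from \eqref{eq:dynkin} that
\begin{equation}\label{eq:frozen}
\E\,\theta(w_\tau)\le CS^2e^{-cS}.
\end{equation}

\emph{Step 4: conclusion.}
Write $f_\tau=go$ and $w_\tau=ho$ with $h=ke^Z$, $Z\in\mathfrak a^+$. Then $\norm{g^Th}\ge\norm h\,\abs{g^Tke_i}$. For every unit vector $v$,
\[
\log\abs{g^Tv}\ge\log\abs{g^T\ell}-\norm g\,\norm{g^{-1}}\,\abs{v-\ell}.
\]
Since $d(o,f_\tau)\le R$, formulas \eqref{eq:reflect} and \eqref{eq:hessian} imply
\[
s\ge D_i(u(W_\tau),f_\tau)\ge D_i(o,w_\tau)+b_\eta^i(f_\tau)-Ce^{CR}\sqrt{\theta(w_\tau)}.
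\]
Taking expectations and using \eqref{eq:submean}, \eqref{eq:gain}, and \eqref{eq:frozen}, we obtain $s\ge s+2-CSe^{CR-cS/2}$. As $R\ge1$, this is false when $S/R$ is large.
\end{proof}

\section{Construction of an approximate solution}\label{sec:approx}

Fix a measurable map $\varphi\colon\B\to\F_Y$. The approximate solution sends $x$ to a center of $\mu_x$. The first proposition also shows that a bound at a single level implies the BMO condition. Its proof adapts the stopping argument behind the theorem of John and Str\"omberg \cite{St}.

\begin{prop}\label{prop:JS}
Suppose that every $\mu_x$ has a $(\Lambda,1/10)$-center. Then there is a smooth map $f\colon X\to Y$ with $M(\mu_x,f(x))\le C(1+\Lambda)$ for all $x$. In particular, $\varphi$ is BMO.
\end{prop}

\begin{proof}
By Harnack's inequality, $\nu_z\le2\nu_x$ for $z$ close to $x$. So there are a locally finite smooth partition of unity $\{\rho_a\}$ and points $p_a$ such that $p_a$ is a $(\Lambda,1/5)$-center of $\mu_x$ whenever $\rho_a(x)>0$. Let $f(x)$ minimize $\sum_a\rho_a(x)d(\cdot,p_a)^2$. Then $f$ is smooth, and $f(x)$ lies in every closed ball containing the points $p_a$ with $\rho_a(x)>0$. By Proposition \ref{prop:centers}(1), $f(x)$ is a $(\Lambda',1/5)$-center of $\mu_x$, where $\Lambda'=C(1+\Lambda)$.

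Fix $\eta,\eta'$. Put $F=(\varphi|\eta')_o-(\varphi|\eta)_o$, with $F=\infty$ where either term is infinite, and put $a=(b_\eta-b_{\eta'})\circ f$. By \eqref{eq:split}, where $F$ is finite,
\begin{equation}\label{eq:difference}
F-a(x)=(\varphi|\eta')_{f(x)}-(\varphi|\eta)_{f(x)}.
\end{equation}
Hence $\nu_x\{\abs{F-a(x)}\le\Lambda'\}\ge3/5$ for every $x$.

Start the Brownian motion at $x$. Let $\sigma_0=0$, and let $\sigma_{j+1}$ be the first time after $\sigma_j$ at which $\abs{a(W_t)-a(W_{\sigma_j})}=3\Lambda'$, or $\infty$ if there is none. The strong Markov property gives
\[
\tfrac35\,\Prob_x(\sigma_1<\infty)\le\nu_x\{\abs{F-a(x)}>\Lambda'\}\le\tfrac25,
\]
and therefore $\Prob_x(\sigma_j<\infty)\le(2/3)^j$. Let $B_j=\{\abs{F-a(x)}\le(3j+1)\Lambda'\}$. On the event $\sigma_j=\infty$ we have $\nu_{W_t}(B_j)\ge3/5$ for all $t$, so $W_\infty\in B_j$ almost surely on this event. Thus $\nu_x(\B\setminus B_j)\le(2/3)^j$, and $\int\abs{F-a(x)}\,d\nu_x\le C\Lambda'$.

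By \eqref{eq:difference},
\[
\int(\varphi|\eta)_{f(x)}\,d\nu_x\le\int(\varphi|\eta')_{f(x)}\,d\nu_x+C\Lambda'.
\]
Averaging over $\eta'$ with respect to $m_{f(x)}$ and using \eqref{eq:average} completes the proof.
\end{proof}

\begin{prop}\label{prop:approx}
Let $f\colon X\to Y$ be continuous, with $M(\mu_x,f(x))\le A$ for all $x$. Then $\norm f_*\le2A+c_0$, and $f$ has boundary value $\varphi$.
\end{prop}

\begin{proof}
Put $I_\eta(x)=\int(\zeta|\eta)_o\,d\mu_x(\zeta)$ and $J(x)=\int\beta_\zeta(f(x))\,d\mu_x(\zeta)$. By \eqref{eq:split},
\[
0\le J+b_\eta\circ f+I_\eta\le A.
\]
The function $J$ is locally bounded and does not depend on $\eta$. The function $I_\eta$ is finite, and $\E_xI_\eta(W_\tau)=I_\eta(x)$ for $\tau=\tau_U$ by \eqref{eq:martingale}. Consequently $\E_xb_\eta(f(W_\tau))-b_\eta(f(x))$ is within $A$ of the number $J(x)-\E_xJ(W_\tau)$, which is independent of $\eta$.

So $\eta\mapsto\E_x(f(W_\tau)|\eta)_{f(x)}$ has oscillation at most $2A$. Its $m_{f(x)}$-average is at most $c_0$, which proves the bound. The assertion on the boundary value follows from \eqref{eq:martingale} and Proposition \ref{prop:centers}(3).
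\end{proof}

\begin{rem}\label{rem:classical}
(1) Let $Y=\HH^{m+1}$ be the unit ball, with $V_1=\R^{m+1,1}$. Then $(\zeta|\eta)_0=2\log(2/\abs{\zeta-\eta})$, and $\varphi$ is BMO if and only if the $\mu_x$ have no atoms and
\[
\sup_{a\in S^m}\ \sup_{x\in X}\iint\left|\log\frac{\abs{\varphi(\xi)-a}}{\abs{\varphi(\xi')-a}}\right|d\nu_x(\xi)\,d\nu_x(\xi')<\infty.
\]
To see this, let $\mu$ have no atoms and put $O(p)=\sup_\eta\iint\abs{(\zeta|\eta)_p-(\zeta'|\eta)_p}\,d\mu\,d\mu$. Changing $p$ changes $(\cdot|\eta)_p-(\cdot|\eta')_p$ by a constant, so averaging over $\eta'$ gives $O(p)\le2O(q)$ for all $p,q$. Clearly $O(p)\le2M(\mu,p)$. Conversely, by \cite{DE} we may move $\mu$ so that $\int\zeta\,d\mu=0$. Then $\int\abs{\zeta-\eta}^2d\mu=2$, so $\abs{\zeta-\eta}\ge1$ on a set of measure at least $1/3$. Hence $M(\mu,0)\le\log4+3O(0)$.

(2) Let $u$ be an inner function on a polydisk, with boundary value $\varphi$. Bounded harmonic functions on the disk pull back under $u$ to bounded harmonic functions, so $\mu_x=m_{u(x)}$. Thus $M(\mu_x,u(x))=c_0$, and $u$ is BMO by Proposition \ref{prop:approx}.
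\end{rem}

\section{Proof of the main theorem}\label{sec:proof}

We use two classical facts about harmonic maps to a Hadamard manifold. The Dirichlet problem with smooth data on a compact manifold with boundary is solvable \cite{Ha}. A harmonic map sending a relatively compact ball into a ball of radius $R$ satisfies an interior gradient bound depending only on $R$ and the geometry of the first ball \cite{Ch}. In particular, locally bounded sequences of harmonic maps subconverge in $C^\infty_{\mathrm{loc}}$. Fix an exhaustion of $X$ by smooth domains $\Omega_n\Subset X$.

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Proposition \ref{prop:JS} provides a smooth map $f$ with $M(\mu_x,f(x))\le C(1+\norm\varphi_*)$. By Proposition \ref{prop:approx}, $\norm f_*\le C(1+\norm\varphi_*)$. Let $u_n$ be harmonic in $\Omega_n$ and equal to $f$ on $\partial\Omega_n$. By Theorem \ref{thm:estimate}, a subsequence converges to a harmonic map $u\colon X\to Y$ with $d(u,f)\le C(1+\norm\varphi_*)$. Hence $M(\mu_x,u(x))\le C(1+\norm\varphi_*)$. By Proposition \ref{prop:approx} again, $u$ has boundary value $\varphi$ and $\norm u_*\le C(1+\norm\varphi_*)$.

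Now let $v$ be any BMO harmonic map with boundary value $\varphi$. Fatou's lemma, applied at the exit times of $\Omega_n$, gives
\begin{equation}\label{eq:center}
M(\mu_x,v(x))\le\norm v_*\qquad\text{for all }x.
\end{equation}
In particular $\norm\varphi_*\le\norm v_*$. By Proposition \ref{prop:centers}(1), $d(u,v)$ is bounded, and Theorem \ref{thm:uniqueness} gives $u=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Put $A=\norm u_*$. For fixed $i,\eta,\eta'$, let $F=(b_\eta^i-b_{\eta'}^i)\circ u$. The increment $F(W_\tau)-F(x)$ is a difference of two summands from \eqref{eq:gromov}, so $\E_x\abs{F(W_\tau)-F(x)}\le2A$ for every $\tau=\tau_U$.

The harmonic functions on $\Omega_n$ with boundary values $F$ therefore subconverge to a harmonic function $\tilde F$ with $\abs{\tilde F-F}\le2A$. Since $\sup_n\E_x\abs{\tilde F(W_{\tau_{\Omega_n}})}<\infty$, the function $\tilde F$ is a difference of nonnegative harmonic functions, and it has a finite limit along almost every path. So almost surely
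\[
\limsup F(W_t)-\liminf F(W_t)\le4A,
\]
simultaneously for all $i$ and all $\eta,\eta'$ in a countable dense set.

Let $\zeta,\zeta'\in\F_Y$ be accumulation points of $u(W_t)$ along such a path. By \eqref{eq:gap} and density,
\[
\abs{\ip{v^i_\zeta,\ell}}\,\abs{\ip{v^i_{\zeta'},\ell'}}\le e^{4A}\abs{\ip{v^i_\zeta,\ell'}}\,\abs{\ip{v^i_{\zeta'},\ell}}\qquad\text{for all }\ell,\ell'\in\cC_i.
\]
The choice $\ell=v^i_\zeta$ shows that $\Sigma(v^i_\zeta)\subset\Sigma(v^i_{\zeta'})$. Hence $\zeta=\zeta'$ by Lemma \ref{lem:schubert}. Thus $u(W_t)$ converges almost surely. Its limit is shift-invariant, so it equals $\varphi(W_\infty)$ for a measurable $\varphi$, unique up to null sets. The proof of \eqref{eq:center} shows that $\varphi$ is BMO, and $u=\cP\varphi$ by part (1).
\end{proof}

Part (3) is contained in the following statement, since BMO maps are nondegenerate.

\begin{prop}\label{prop:continuity}
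Let $\varphi_n\to\varphi$ in measure, with $\sup_n\norm{\varphi_n}_*<\infty$. Suppose that $\varphi$ is nondegenerate, or that $\cP\varphi_n(x_0)$ is bounded for some $x_0$. Then $\varphi$ is BMO and $\cP\varphi_n\to\cP\varphi$ in $C^\infty_{\mathrm{loc}}$.
\end{prop}

\begin{proof}
Put $u_n=\cP\varphi_n$ and $\mu_x^n=(\varphi_n)_*\nu_x$. By \eqref{eq:center}, $M(\mu_x^n,u_n(x))\le A$ for some $A$ independent of $n$ and $x$. By Proposition \ref{prop:centers}(1) and (2), the first alternative in the hypothesis implies the second.

By Harnack's inequality, $M(\mu_x^n,u_n(x_0))$ is bounded locally uniformly in $x$. So $(u_n)$ is locally bounded, by Proposition \ref{prop:centers}(1). Any limit $u$ of a subsequence is harmonic, and $M(\mu_x,u(x))\le A$ by Fatou's lemma. Hence $\varphi$ is BMO, and $u=\cP\varphi$ by Proposition \ref{prop:approx} and uniqueness.
\end{proof}

\section{Harmonic maps between symmetric spaces}\label{sec:symmetric}

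Let $X=G/K_X$ be a symmetric space of noncompact type, whose base point we also denote by $o$. Brownian motion converges in $\overline X$ to $W_\infty\in\F_X$, and $\nu_x$ is the probability measure invariant under the stabilizer of $x$ \cite{Fu,GJT}. For $g\in G$ and $h\in H$, we have $\norm{h\varphi g}_*=\norm\varphi_*$, and uniqueness gives $\cP(h\varphi g)=h(\cP\varphi)g$.

\begin{prop}\label{prop:normal}
Let $\varphi$ satisfy (a), (b), or (c) of Theorem \ref{thm:symmetric}. Every sequence $g_n\in G$ has a subsequence for which there are $h_n\in H$ such that $h_n\varphi g_n$ converges in measure to a nondegenerate map.
\end{prop}

\begin{proof}
In case (c), let $f$ be the quasi-isometric embedding, and choose $h_n$ with $h_nf(g_no)=o$. The boundary maps $h_n\varphi g_n$ are then uniformly bi-H\"older. They subconverge uniformly to an injective map, which is nondegenerate.

In cases (a) and (b), write $g_n=k_ne^{Z_n}k_n'$ by the Cartan decomposition of $G$. We may assume that $k_n\to k$, that $k_n'$ converges, and that each $\alpha(Z_n)$ converges in $[0,\infty]$. The group $K_X$ preserves $\nu_o$ and acts continuously for convergence in measure, so we may drop $k_n'$.

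We identify the nilpotent groups $N_X^-$ and $N_Y^-$ with the open Bruhat cells of $\F_X$ and $\F_Y$, which have full measure. In this chart $e^{Z}$ acts by conjugation, multiplying $\mathfrak g_{-\beta}$ by $e^{-\beta(Z)}$, and the distributions $\cD_\alpha$ are left-invariant. The left cosets of $N_\alpha^-=\exp(\mathfrak g_{-\alpha}\oplus\mathfrak g_{-2\alpha})$ are dense open subsets of slices.

\emph{Step 1: the case where $\alpha(Z_n)\to\infty$ for all simple $\alpha$.}
Let $r_n\to0$ be the largest of the numbers $e^{-\alpha(Z_n)}$. We may assume that it is attained by one fixed root $\alpha$. After passing to a subsequence, choose convergent $\kappa_n\in K$ so that $\Phi_n=\kappa_n\varphi k_n$ sends $1\in N_X^-$ to $1\in N_Y^-$. Near $1$, the maps $\Phi_n$ converge to a map $\Phi$, in $C^1$ in case (a) and in $C^\infty$ in case (b).

In case (a), let $Z^1\in\mathfrak a$ satisfy $\gamma(Z^1)=1$ for every simple root $\gamma$ of $Y$. Put $\psi_n=e^{(\log r_n)Z^1}\Phi_ne^{Z_n}$. Let $\beta$ be a simple root of $X$, $E\in\mathfrak g_{-\beta}$, and $y\in N_X^-$. Since $d\varphi(\cD_\beta)\subset\bigoplus\cD_\gamma$, the left logarithmic derivative of $t\mapsto\psi_n(ye^{tE})$ converges locally uniformly to $c_\beta\,d\Phi_1(E)$. Here $c_\beta=\lim e^{-\beta(Z_n)}/r_n$ along a subsequence, and $c_\alpha=1$.

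The sets $\exp\mathfrak g_{-\beta}$ generate $N_X^-$, so $\psi_n$ converges pointwise to a map $\psi$. By hypothesis, some $E\in\mathfrak g_{-\alpha}$ has image $E'=d\Phi_1(E)=\sum_\gamma E_\gamma$ with every $E_\gamma\in\mathfrak h_{-\gamma}$ nonzero. We have $\psi(ye^{tE})=\psi(y)e^{tE'}$. By Fubini's theorem, $\psi$ is nondegenerate provided that the polynomial $t\mapsto\ip{e^{tE'}e_i,\ell}$ is nonzero for all $i$ and all $\ell\in\cC_i\setminus\{0\}$.

Let $\ell_\infty$ be the leading coefficient of $e^{tE'^T}\ell$. It belongs to $\cC_i$ and is killed by $E'^T$. By the Bruhat decomposition, it is a multiple of $\mathsf n\mathsf we_i$, where $\mathsf n$ lies in the unipotent radical of $P$ and $\mathsf w\in K$ normalizes $\mathfrak a$. The kernel of $E'^T$ is $Z^1$-invariant, so it contains the lowest $Z^1$-eigencomponent $\mathsf we_i$ of this vector. Separating weights gives $E_\gamma^T\mathsf we_i=0$ for each $\gamma$. Since $E_\gamma$ and $E_\gamma^T$ generate a copy of $\mathfrak{sl}_2$, it follows that $\ip{\mathsf w\chi_i,\gamma}\ge0$. Thus $\mathsf w\chi_i$ is dominant and equals $\chi_i$. Hence $\ell_\infty\in\R e_i$, and the polynomial is nonzero.

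In case (b), use exponential coordinates. The restriction of $\Phi$ to $N_\alpha^-$ has a nonzero Taylor coefficient of some order $j\ge1$. Let $T_n=(T_n',T_n'')$, with values in $\mathfrak h_{-\gamma}\oplus\mathfrak h_{-2\gamma}$, be the Taylor polynomial of order $4j$ of $\Phi_ne^{Z_n}$. Then $T_n\to0$ and $\norm{T_n}\ge c'r_n^{2j}$ for some $c'>0$, and the remainder is $O(r_n^{4j+1})$ on compact sets.

Put $\varepsilon_n=\max(\norm{T_n'},\norm{T_n''}^{1/2})$, and compose with the element of $H$ that acts by $(y',y'')\mapsto(y'/\varepsilon_n,y''/\varepsilon_n^2)$. The remainder becomes $O(r_n)$. So a subsequence converges locally uniformly to a nonzero polynomial map vanishing at the origin. Its level sets are null, which in rank one means that it is nondegenerate.

\emph{Step 2: the restriction of $\varphi$ to each slice is nondegenerate.}
A slice is the boundary of a rank-one symmetric space $X'$, and the restriction $\varphi'$ satisfies the same hypothesis as $\varphi$. Suppose that $\{(\varphi'|\eta)_o=\infty\}$ has positive measure. Then its harmonic measure tends to $1$ along some divergent sequence $g_n'o$ in $X'$. For large $n$ and any $h_n$, the law of $h_n\varphi'g_n'$ therefore has no $(\Lambda,1/10)$-center, for any $\Lambda$. This contradicts Step 1 for $X'$ and Proposition \ref{prop:centers}(2).

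\emph{Step 3: the case where some $\alpha(Z_n)$ is bounded.}
Conjugation by $e^{Z_n}$ converges to an endomorphism $\pi$ of $N_X^-$, which restricts to an automorphism of $N_\alpha^-$. Thus $\varphi g_n\to\varphi k\pi$ pointwise. The map $k\pi$ sends each left coset of $N_\alpha^-$ diffeomorphically onto a dense open subset of a slice. By Step 2 and Fubini's theorem, $\varphi k\pi$ is nondegenerate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
\emph{Existence.}
There is $\Lambda$ such that every $\mu_x$ has a $(\Lambda,1/10)$-center. Otherwise we could choose $g_n$ so that $\mu_{g_no}$ has no $(n,1/10)$-center, contrary to Propositions \ref{prop:normal} and \ref{prop:centers}(2). So $\varphi$ is BMO by Proposition \ref{prop:JS}. Let $u=\cP\varphi$.

Harnack's inequality holds uniformly on the unit balls of $X$. By \eqref{eq:center} and Proposition \ref{prop:centers}(1), their images under $u$ have bounded diameter. The gradient estimate then bounds $\abs{du}$. If $x\to\xi\in\F_X$, then $\nu_x\to\delta_\xi$, so $u(x)\to\varphi(\xi)$ by Proposition \ref{prop:centers}(3).

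From now on $Y$ has rank one, so $b_\eta$ and $\beta_\zeta$ are positive multiples of the Busemann functions of $\eta$ and $\zeta$.

\emph{Continuity on $\overline X$.}
Let $x_n\to z\in\overline X$. Write $x_n=g_no$, where $g_n$ is the transvection along the segment from $o$ to $x_n$. In each of the representations defining $\overline X$, we have $g_n=Q_{x_n}^{1/2}$. So $g_n/(\tr Q_{x_n})^{1/2}$ converges to a nonzero matrix that depends only on $z$. Its kernel contains $v_\xi$ only for a null set of $\xi$. Hence $g_n$ converges almost everywhere on $\F_X$ to a map $\pi_z$ that depends only on $z$, and $\varphi g_n\to\varphi\pi_z$.

Suppose $z\notin\F_X$. The computation in Step 3 above shows that the support of $\lim\nu_{x_n}$ contains a slice. As $\varphi$ is continuous and nonconstant there, $\lim\mu_{x_n}$ is not a Dirac mass. This forces $u(x_n)$ to be bounded. Indeed, suppose that $u(x_n)\to\zeta_0\in\F_Y$ along a subsequence, and fix $\eta\ne\zeta_0$. By \eqref{eq:split}, $(\zeta|\eta)_{u(x_n)}\to\infty$ uniformly for $\zeta$ outside any neighborhood of $\zeta_0$. Then \eqref{eq:center} gives $\mu_{x_n}\to\delta_{\zeta_0}$, which is excluded.

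Proposition \ref{prop:continuity} now shows that $u(x_n)=\cP(\varphi g_n)(o)$ converges to $\cP(\varphi\pi_z)(o)\in Y$. Thus $u$ has a limit at every point of $\overline X$. The resulting extension is continuous and satisfies \eqref{eq:corner}.

\emph{Uniqueness.}
Let $v$ be harmonic with bounded energy density and a continuous extension satisfying \eqref{eq:corner}. By Theorem \ref{thm:uniqueness}, it suffices to bound $\rho=d(u,v)$. Constants may now depend on $u$ and $v$, but not on the point at which $\rho$ is estimated.

We first claim that there is $T$ such that
\begin{equation}\label{eq:expansion}
\E_x\,D\bigl(u(x),u(W_{\tau_{B(x,T)}})\bigr)\ge\norm u_*+2\qquad\text{for all }x.
\end{equation}
The left side is nondecreasing in $T$, by subharmonicity. Suppose that the inequality fails for $T=n$ at $x=g_no$, for every $n$. By Propositions \ref{prop:normal} and \ref{prop:continuity}, suitable maps $h_nug_n$ subconverge to some $\cP\psi$. For this limit the expectation at $o$ is bounded in $T$. This is impossible, because $\cP\psi(W_t)$ tends to infinity almost surely.

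Fix $\eta\in\F_Y$. Given $x_0\in X$, move both maps so that $u(x_0)=o$ and $v(x_0)$ lies on the ray from $o$ to $\eta$. Along a Brownian path from $x_0$, let $x_{j+1}$ be the next exit point from $B(x_j,T)$, and put $p_j=u(x_j)$. The steps $d(p_j,p_{j+1})$ are uniformly bounded. By \eqref{eq:expansion} and \eqref{eq:split}, the increments of $b_\eta(p_j)$ have conditional mean at least $2$. Hence $e^{-\delta(b_\eta(p_j)-j)}$ is a supermartingale for some constant $\delta>0$.

Let $\sigma$ be the first $j$ with $b_\eta(p_j)<j/2-N$, where $N>0$. Then $\Prob(\sigma=j)\le e^{-\delta(N+j/2)}$. We fix $N$ so large that
\begin{equation}\label{eq:sigma}
\Prob(\sigma<\infty)\le\E[\sigma;\sigma<\infty]\le1/2.
\end{equation}
Use horospherical coordinates $\overline Y\setminus\{\eta\}\cong N_\eta\times[0,\infty)$, with $\eta$ at infinite height. For $j\le\sigma$, the height of $p_j$ is at most $Ce^{-cj}$. The corresponding steps in the nilpotent group $N_\eta$ thus have geometrically decaying length in a left-invariant metric. So all $p_j$ with $j\le\sigma$ lie in a compact set $\cK_0\subset\overline Y\setminus\{\eta\}$, independent of $x_0$ and of the path.

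In pinched negative curvature, the closed convex hull of a closed subset of $\overline Y$ has no additional points at infinity (\cite{An}; see \cite[\S2.5]{Bo}). Hence $\cK_0$ has a closed convex neighborhood $\cK$ in $\overline Y$ with $\eta\notin\cK$. The function $F=d(v,\cK\cap Y)$ is subharmonic. Since $b_\eta$ is bounded below on $\cK\cap Y$, we have $F(x_0)\ge\rho(x_0)-C$. Optional stopping gives
\[
\rho(x_0)-C\le\E[F(x_\sigma);\sigma\le j]+\E[F(x_j);\sigma>j].
\]

As $p_\sigma\in\cK$ and $\rho$ is Lipschitz, $F(x_\sigma)\le\rho(x_\sigma)\le\rho(x_0)+C\sigma$. By \eqref{eq:sigma}, the first term is at most $\rho(x_0)/2+C$. For the second term, recall that $u=v$ on $\F_X$. So there is an open neighborhood $\mathcal N$ of $\F_X$ such that $F=0$ on $X\cap\mathcal N\cap u^{-1}(\cK_0)$. By \eqref{eq:corner}, $F$ is bounded outside $\mathcal N$, and $\Prob(x_j\notin\mathcal N)\to0$. The second term therefore tends to zero as $j\to\infty$. We conclude that $\rho(x_0)\le C$.
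\end{proof}

Finally, in case (c) the map $\cP\varphi$ is at bounded distance from the given quasi-isometric embedding $f$. Indeed, for any sequence $g_n$ we chose $h_n$ with $h_nf(g_no)=o$, and Proposition \ref{prop:continuity} shows that $h_n\cP\varphi(g_no)$ converges along a subsequence.

\end{document}
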